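\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb{R}}
\def\p{\partial}
\def\sM{\mathsf{M}}
\def\sW{\mathsf{W}}
\def\sG{\mathsf{G}}
\def\su{\mathsf{u}}
\def\Ll{\mathcal{L}}
\def\Nn{\mathcal{N}}
\def\Mm{\mathcal{M}}
\def\Rr{\mathcal{R}}
\def\Cc{\mathcal{C}}
\def\Hh{\mathcal{H}}
\def\bE{\mathbb{E}}
\def\bF{\mathbb{F}}
\def\bW{\mathbb{W}}
\def\core#1{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Loss of uniqueness from smooth, strictly mixed data]
{Loss of uniqueness from smooth, strictly mixed data in degenerate Cahn-Hilliard models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-flux and the classical degenerate Cahn-Hilliard models in the deep quench limit, and the thin-film equation with linear mobility. We prove that uniqueness can fail for initial data that are smooth and stay away from the pure phases. The classical solution issued from our data touches a pure phase at one point and one instant. It then splits into a continuum of solutions, which are again smooth and away from the pure phases. There is no forcing, and every branch satisfies the energy identity. Such data exist arbitrarily close in $H^1$ to every one-dimensional profile that attains a pure phase, and they give planar examples in higher dimensions. The proof constructs a moving neck that closes at a high polynomial rate and whose height obeys a non-Lipschitz differential equation.
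\end{abstract}

\maketitle

\section{Motivation and presentation of the problem}

\subsection{Introduction}
This paper concerns the initial value problem for the two-flux Cahn-Hilliard system
\begin{subequations}\label{eq:syst}
\begin{align}
\p_t c_i-\nabla\cdot(m_ic_i\nabla\mu_i)&=0\quad\text{for } i\in\{1,2\},\\
c_1+c_2&=1,\\
\mu_1-\mu_2&=-\alpha\Delta c_1+\chi(1-2c_1)
\end{align}
\end{subequations}
in a bounded convex domain $\Omega\subset\R^N$, $N\le3$. The constants $m_1,m_2,\alpha,\chi$ are positive, and the normal components of $\nabla c_i$ and $c_i\nabla\mu_i$ vanish on $\p\Omega$. This is the deep quench case of the model of E and Palffy-Muhoray \cite{EP} and Otto and E \cite{OE}. Canc\`es, Matthes and Nabet \cite{CMN} constructed global weak solutions as limits of subsequences of a minimizing movement scheme for the energy
\[
\mathcal E(c)=\int_\Omega\Big(\frac\alpha2|\nabla c_1|^2+\chi c_1c_2\Big)dx .
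\]
Their theorem leaves open whether the initial state determines the evolution. The same question arises for the local model studied by Elliott and Garcke \cite{EG},
\begin{equation}\label{eq:local}
\p_tc=\nabla\cdot(\eta_0(c)\nabla\mu),\qquad \mu=-\alpha\Delta c+\chi(1-2c),\qquad
\eta_0(c)=\frac{m_1m_2c(1-c)}{m_1c+m_2(1-c)},
\end{equation}
and for the thin-film equation
\begin{equation}\label{eq:tfe}
u_t+(uu_{xxx})_x=0 .
\end{equation}

The most favourable case is that of smooth data which are \emph{strictly mixed}, meaning $0<c_1<1$ on $\overline\Omega$, or $u>0$ for \eqref{eq:tfe}. The problem then starts out uniformly parabolic and without a free boundary. We show that uniqueness fails even in this case. The evolution creates the degeneracy by itself, at a single instant, and continues from there in infinitely many ways.

The mechanism is derived formally in Section~\ref{ssec:formal} and compared with earlier work in Section~\ref{ssec:comp}. Section~\ref{sec:main} introduces a moving frame and an approximate solution, and states the main result, Theorem~\ref{thm:main}. Section~\ref{sec:proof} contains its proof.

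\subsection{Derivation of the branching mechanism}\label{ssec:formal}
The computations of this section are formal and are not used later. Equation \eqref{eq:tfe} has the travelling wave $u=z^2+6z^3$, with $z=x-36t$, which has a double zero. Lift this zero to a small height $h(t)$, and suppose that $u_{xx}$ drops by a small amount $\epsilon(t)$ from the left to the right of the resulting neck. In the moving frame, the leftward flux $q(t)$ is nearly constant across the neck. Integrating $u_{xxx}\approx-q/(z^2+h)$ gives
\[
q=\frac{\epsilon\sqrt h}{\pi}.
\]
Because of the cubic term, the mobility is larger on the right than on the left, and this flux changes the height of the neck. We shall find that
\[
\dot h=3q+g ,
\]
where $g$ is the contribution of the outer solution. Both $\epsilon$ and $g$ can be prescribed through the expansion of the outer solution at the point $(0,0)$. For a large multiple $p$ of $4$, we choose them so that
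\begin{equation}\label{eq:ode}
\dot h=4p\,t^{p/2-1}\sqrt h-3p\,t^{p-1}.
\end{equation}
The solution $h=t^p$ describes a neck that closes at $t=0$ and opens again. The linearization of \eqref{eq:ode} at this solution is $\dot\xi=2p\,\xi/t$. It has the solution $\xi=t_+^{2p}$, which vanishes for $t\le0$ and is much smaller than $t^p$. We therefore expect a one-parameter family of solutions with a common past.

The main difficulty is to reach this configuration from positive data. The outer solution must have a prescribed expansion at a \emph{future} point, whereas the equation cannot be solved backward in time. We deal with this by constructing a right inverse of the principal linear operator among functions that vanish to high order at that point (Proposition~\ref{prop:inverse}).

\subsection{Comparison with earlier results}\label{ssec:comp}
Uniqueness of weak solutions of the degenerate Cahn-Hilliard equation is listed as open in the recent paper \cite{CGR}. For related Wasserstein gradient flows, weak-strong uniqueness is known as long as a regular, strictly positive solution exists \cite{HHL}.

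More is known for thin-film equations. The weak solutions of Bernis and Friedman \cite{BF} are not unique for data with zeros, as shown by Beretta, Bertsch and Dal Passo \cite{BBD}, because the behaviour at the free boundary is left undetermined. See also \cite{CKV} for solutions that lift a zero of the datum. The entropy estimates of \cite{BBD,BP} single out solutions with zero contact angle. Uniqueness results for these are available near the stationary solution $x_+^2$ \cite{GKO,John} and for a Dirac mass \cite{MMT}. Taranets and Chugunova \cite{TC} prove uniqueness in a class that prescribes the behaviour at contact points and excludes the lifting of a zero. In our examples the datum has no zero, and there is no interval of time on which a contact angle could be prescribed.

Our solutions touch down in finite time. For \eqref{eq:tfe}, this phenomenon was studied numerically and by matched asymptotics in \cite{CDG,ABB}, and we take the constant-flux description of a neck from that literature. Pinch-off in finite or infinite time under pressure boundary conditions is proved in \cite{CENV}. Finite-time rupture for mobilities $u^n$ with $0<n<1$ is the subject of \cite{Rup}. Two further ideas are borrowed. Non-uniqueness through an unstable mode that is invisible at the singular time is the scenario of Jia and \v Sver\'ak \cite{JS}. Subtracting Taylor polynomials to obtain solutions with a prescribed order of vanishing goes back to Bers \cite{Bers}.

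\section{Planar solutions, moving frame and main result}\label{sec:main}

\subsection{Planar solutions}
For solutions depending on one space variable, the total flux in \eqref{eq:syst} vanishes, and \eqref{eq:syst} reduces to \eqref{eq:local}. We therefore study, on a bounded open interval $I$,
\begin{equation}\label{eq:P}
u_t+\big(\eta(u)\,(u_{xx}+f(u))_x\big)_x=0,\qquad u_x=u_{xxx}=0\ \text{ on }\p I,
\end{equation}
where, for some $u^+\in(0,\infty]$,
\begin{equation}\label{eq:H}
\eta,f\in C^\infty([0,u^+)),\qquad \eta(0)=0<\eta'(0),\qquad \eta>0\ \text{ on }(0,u^+).
\end{equation}
Equation \eqref{eq:local} corresponds to $\eta=\alpha\eta_0$, $f(u)=2\chi u/\alpha$, $u^+=1$. Equation \eqref{eq:tfe} corresponds to $\eta(u)=u$, $f=0$. After rescaling time and translating, we assume $\eta'(0)=1$ and $0\in I$. We extend $\eta$ and $f$ smoothly to small negative arguments.

\subsection{The moving frame and the approximate solution}\label{ssec:approx}
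Fix an even $\omega\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and let $\omega_r=\omega(\cdot/r)$. For a small fixed $r_0$ and small $|t|$,
\[
X(y,t)=y+(36t+y^2)\,\omega_{r_0}(y)
\]
is a diffeomorphism of $\bar I$ which is the identity near $\p I$. We look for $u=U_x$, where $U_t+\eta(u)(u_{xx}+f(u))_x=0$, and we set
\[
U(X(y,t),t)=X_y^{3/2}\,Y(y,t).
\]
Primes on functions of $(y,t)$ denote $y$-derivatives. Then
\[
u=\su[Y]:=X_y^{1/2}Y'+\tfrac32X_y^{-1/2}X_{yy}Y .
\]
We have $\p_x^4=X_y^{-4}(\p_y^4-6X_y^{-1}X_{yy}\p_y^3+\dots)$. The exponent $3/2$, which is the classical Laguerre-Forsyth normalization, therefore removes $Y'''$ from $U_{xxxx}$. The equation becomes
\begin{equation}\label{eq:N}
\Nn[Y]:=Y_t+\sM[Y]\,\sW[Y]=0,\qquad \sM[Y]=X_y^{-4}\eta(\su[Y]),\qquad \sW[Y]=Y''''+\sG[Y],
\end{equation}
where, with $u=\su[Y]$ and smooth coefficients $a_j(y,t)$,
\[
\sG[Y]=a_2Y''+a_1Y'+a_0Y+X_y^{3/2}\p_yf(u)+X_y^{5/2}\,\frac{(X_y^{3/2})_tY-X_tu}{\eta(u)} .
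\]
The boundary conditions hold if $Y_t=Y''=0$ on $\p I$.

We call $u_*\in C^\infty(\bar I)$ a \emph{reference profile} if it is constant near $\p I$, satisfies $0<u_*<u^+$ except at $0$, and if
\[
M_*(y):=X_y^{-4}\eta(u_*(X))\big|_{t=0}\quad\text{equals $y^2$ on some interval }[-r_1,r_1],\quad r_1\le r_0/2 .
\]
The last condition only fixes the germ of $u_*$ at $0$. Fix such a profile, and let $Y_*(y)$ correspond at $t=0$ to $U=\int_0^xu_*$.

Near $y=0$ we have $X_y=1+2y$ and $X_t=36$, and the function $u/\eta(u)$ is smooth. For $Y$ close to $Y_*$ in $C^1$, it follows that $\sG[Y]$ is a smooth function of $(y,t,Y,Y',Y'')$, affine in $Y''$. It equals $-36$ when $y=Y=Y'=Y''=0$. Moreover,
\begin{equation}\label{eq:jet}
\su[Y](0)=Y'(0)+3Y(0),\qquad \sM[e_3y^3+e_4y^4+\dots]=3e_3y^2+(4e_4-18e_3)y^3+O(y^4).
\end{equation}
In particular $Y_*=\frac13y^3+\frac32y^4+O(y^5)$. In this frame the mobility is even to leading order. The asymmetry has moved into the term $3Y(0)$, which explains the term $3q$ in Section~\ref{ssec:formal}.

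Let $p$ be a large multiple of $16$. On $Q=I\times(-T,T)$ we set
\[
\tau=|t|,\qquad \ell=t^{p/2},\qquad q=\tfrac{4p}{3}t^{p-1},\qquad
\varrho=(M_*+t^p)^{1/2},\qquad d=(M_*^2+t^2)^{1/4}.
\]
Thus $\ell$ is the width of the neck and $\varrho^2$ is the expected mobility. The function $d\simeq|y|+\sqrt\tau$ is the parabolic distance to the origin, and $C^{-1}d^p\le\varrho\le Cd$. Below, $r\le r_1$ is a small radius and $T\le r^2/4$. Constants $C$ may depend on $p$ and $u_*$, but not on $r$ or $T$. Constants $C_r$ may also depend on $r$. The letter $\kappa$ denotes exponents that do not depend on $p$.

\begin{prop}\label{prop:approx}
If $p$ is large and $r$ is small, there is a function $\bar Y$, smooth on $\bar Q\setminus\{(0,0)\}$ and equal to $Y_*$ for $|y|\ge r$, such that $\bar Y'''$ is bounded, $\|\bar Y(t)-Y_*\|_{C^2}\le Cr$, and
\begin{gather}
\sM[\bar Y]=\varrho^2(1+\beta_1+\beta_2),\qquad
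|\p_y^j\beta_1|\le Cr^{3/4}d^{5/4-j}\ \ (j\le2),\qquad |\beta_2|\le Crd^{p/2+2},\label{eq:Mbar}\\
\sW[\bar Y]=-q/\varrho^2+W_1,\qquad |W_1|\le C_r\big(\varrho+d^{2p-\kappa}/\varrho\big),\label{eq:Wbar}\\
|\Nn[\bar Y]|\le C_r\,d^{3p-\kappa}.\label{eq:Rbar}
\end{gather}
\end{prop}

\begin{proof}
We write $O_*(d^k)$ for a quantity bounded by $Cd^{k-\kappa}$. This absorbs factors $|\log\varrho|$. We write $\mathcal O(k)$ for a smooth function whose Taylor series at the origin contains only monomials $y^it^j$ with $i+2j\ge k$. In Steps 1 to 4 we work near the origin, where $\varrho^2=y^2+\ell^2$.

\emph{Step 1: two solutions with a double zero.} Insert $A=\sum_{j=3}^{4p}e_j(t)y^j$ into
\[
A''''=-\sG[A]-A_t/\sM[A].
\]
The coefficient of $y^j$ on the right involves only $e_3,\dots,e_{j+2}$ and their first derivatives. Given $e_3(t)>0$, we can therefore determine the other coefficients recursively so that $\Nn[A]=O(|y|^{4p-1})$. We get $e_4=3/2$, and $e_j$ is a smooth function of $t$ and of the derivatives of $e_3$ of order at most $(j-3)/2$.

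From now on $A$ is the polynomial with $e_3=\frac13$. We let $A^+$ be the one with $e_3=\frac13-\frac\epsilon6$, where $\epsilon=\pi q/\ell=\frac{4\pi p}3t^{p/2-1}$. Then
\[
A-Y_*=O(y^5),\quad \sM[A]=y^2+O(y^4),\quad \sW[A]=O(y^3),\quad A^+-A=-\tfrac\epsilon6y^3+y^5\mathcal O(p-4).
\]

\emph{Step 2: height and flux.} Let $\sM_A,\sW_A,\Nn_A$ be the linearizations of $\sM,\sW,\Nn$ at $A$. By Step 1,
\[
\Nn_AD=\sM[A]\big(D''''+y^{-2}(1+O(y^2))D_t+\mathcal BD\big),
\]
where $\mathcal B$ is a second-order operator in $y$ with smooth coefficients. We look for $D=D_1+D_2\log|y|$, with $D_1,D_2$ polynomials of degree $4p$ in $y$ and
\[
D_1=\tfrac43t^p-3t^py+O(y^4),\qquad D_2=O(y^2).
\]
We have $(y^2\log|y|)''''=-2/y^2$ and $(y^3\log|y|)''''=6/y$. The terms $y^{-2}$ and $y^{-1}$ in the bracket thus determine the coefficients of $y^2$ and $y^3$ in $D_2$. For $j\ge0$, the terms $y^j\log|y|$ and $y^j$ determine the coefficients of $y^{j+4}$ in $D_2$ and $D_1$ from those of index at most $j+2$. A coefficient of index $j$ is linear in $t^p$ and its derivatives of order at most $j/2$. Hence $\Nn_AD=O(|y|^{4p-2})$, with
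\[
D_1=\tfrac43t^p-3t^py+y^4\mathcal O(2p-4),\qquad D_2=\tfrac q2y^2+y^3\mathcal O(2p-3).
\]

\emph{Step 3: the neck.} Let $A^\circ=A^+$ for $y>0$ and $A^\circ=A$ for $y<0$. Then $A^\circ+D=A+D_1+\Sigma+K$, where
\[
\Sigma=-\tfrac\epsilon6y_+^3+\tfrac q2y^2\log|y|,\qquad K=y_+^5\,\mathcal O(p-4)+y^3\log|y|\;\mathcal O(2p-3).
\]
We regularize this function by setting $Y^{\rm loc}=A+D_1+q\Gamma+(1-\omega_\ell)K$, with
\[
\Gamma=-\frac{y^3-3\ell^2y}{6\ell}\Big(\frac\pi2+\arctan\frac y\ell\Big)+\frac{3y^2-\ell^2}{6}\log\varrho-\frac{y^2}6 .
\]
Up to a cubic polynomial, $\Gamma$ equals $-\frac1{6\ell}\operatorname{Im}[(y-i\ell)^3\log(y-i\ell)]$. Hence $\Gamma''''=-1/\varrho^2$, and $\p_y^j(q\Gamma)=O_*(d^p)\varrho^{3-j}$ for $j\le3$. For $|y|\ge\ell$, expanding in $\ell/y$ gives
\begin{equation}\label{eq:E}
E:=q\Gamma-\Sigma=q\Big(\frac\pi2\ell y_+-\frac{\ell^2}6\log|y|+\ell^2e(\ell/y)\Big),\qquad E''''=\frac{q\,t^p}{y^2\varrho^2},
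\end{equation}
with $e$ smooth on $[-1,1]$. In particular $Y^{\rm loc}$ is smooth across $t=0$ for $y\ne0$. We have obtained
\[
Y^{\rm loc}=A+\tfrac43t^p-3t^py+P,\qquad \p_y^jP=O_*(d^p)\varrho^{3-j}\quad(j\le3).
\]
Using \eqref{eq:jet} and $t^p|y|\le\ell\varrho^2$, we deduce
\begin{equation}\label{eq:loc}
\sM[Y^{\rm loc}]=\sM[A]+t^p+O_*(d^p)\varrho^2,\qquad
\sW[Y^{\rm loc}]=-\frac q{\varrho^2}+O(\varrho)+\frac{O_*(d^{2p})}{\varrho}.
\end{equation}

\emph{Step 4: the residual.} If $|y|\le\ell$, then $\varrho\simeq d^p$ and $Y^{\rm loc}_t=q+O_*(d^{3p})$. So \eqref{eq:loc} gives $\Nn[Y^{\rm loc}]=O_*(d^{3p})$.

If $|y|\ge\ell$, then $|y|\simeq\varrho\ge C^{-1}d^p$ and $Y^{\rm loc}=A^\circ+D+E$. Here $D,D',D''$ are $O_*(d^{2p})$, while $E,E',yE'',E_t$ are $O_*(d^{3p})$. Taylor's formula gives
\[
\sM[Y^{\rm loc}]=\sM[A^\circ]+\sM_AD+O_*(d^{3p}),\qquad
\sW[Y^{\rm loc}]=\sW[A^\circ]+\sW_AD+E''''+O_*(d^{3p})/|y| ,
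\]
where
\begin{align*}
\sM[A^\circ]&=\sM[A]+O_*(d^p)y^2,& \sM_AD&=t^p+O_*(d^{2p})|y|,\\
\sW[A^\circ]&=\sW[A]+O_*(d^p),& \sW_AD+E''''&=-q/\varrho^2+O_*(d^{2p})/|y| .
\end{align*}
Multiplying out, we find
\[
\Nn[Y^{\rm loc}]=\Nn[A^\circ]+\Nn_AD+y^2E''''-q\,t^p/\varrho^2+O_*(d^{3p}).
\]
By \eqref{eq:E} and Steps 1 and 2, this is $O_*(d^{3p})$.

\emph{Step 5: gluing.} Set
\[
\bar Y=Y_*+\omega_r(Y^{\rm loc}-Y_*),\qquad \beta_1=\sM[Y_*+\omega_r(A-Y_*)]/M_*-1,
\]
and define $\beta_2$ by the identity in \eqref{eq:Mbar}. For $|y|\le r$ we have $|\p_y^j\beta_1|\le C|y|^{2-j}$, and \eqref{eq:loc} gives $\beta_2=O_*(d^p)$. This includes the zone $r/2\le|y|\le r$, where $\varrho\simeq d\simeq r$. For $|y|\ge r$, the function $\beta_1$ vanishes unless $|y|\ge r_0/2$, it is $O(T)$ together with its $y$-derivatives, and $|\beta_2|\le Ct^p/d^2$. This proves \eqref{eq:Mbar}. The bounds \eqref{eq:Wbar} and \eqref{eq:Rbar} follow from Steps 3 and 4 for $|y|\le r/2$, and from smoothness elsewhere.
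\end{proof}

\subsection{Weak solutions}
We recall the notion of solution of \cite[Definition 2.3]{CMN}.

\begin{Def}\label{def:weak}
A weak solution of \eqref{eq:syst} consists of functions $c_i\ge0$ and $\mu_i$ with the following properties.
\begin{itemize}
\item $c_i\in L^\infty(\R_+;H^1)\cap L^2_{\rm loc}(\R_+;H^2)\cap C(\R_+;L^2)$, and $c_i$ has zero normal derivative on $\p\Omega$.
\item $\mu_i\in L^2_{\rm loc}(\R_+;L^2)$, with $L^{3/2}$ in space if $N=3$. Moreover $c_i\nabla\mu_i\in L^2(\Omega\times\R_+)$, and $\int_\Omega(c_1\mu_1+c_2\mu_2)=0$ for a.e.\ $t$.
\item The first equation of \eqref{eq:syst} holds weakly with the no-flux condition, and the other two hold almost everywhere.
\end{itemize}
\end{Def}

By \cite[Theorem 2.4]{CMN}, such a solution exists for all $c_i^0\in H^1(\Omega)$ with $c_i^0\ge0$, $c_1^0+c_2^0=1$ and positive masses. Our main result is the following.

\begin{thm}[Branching from smooth positive data]\label{thm:main}
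Assume \eqref{eq:H}. Let $u^\sharp\in H^1(I)$ satisfy $0\le u^\sharp\le u^+$ and $\min u^\sharp=0$, and let $\varepsilon>0$. Then there exist $x_*\in I$, $t_*\in(0,\varepsilon)$, a datum
\[
u^0\in C^\infty(\bar I),\qquad 0<u^0<u^+\ \text{ on }\bar I,\qquad \|u^0-u^\sharp\|_{H^1}<\varepsilon,
\]
and pairwise distinct functions $u^\lambda\in C([0,2t_*];H^1(I))\cap L^2(0,2t_*;H^2(I))$, $\lambda\in[0,1]$, such that:
\begin{itemize}
\item[(i)] $u^\lambda(\cdot,0)=u^0$, and all the $u^\lambda$ coincide for $t\le t_*$;
\item[(ii)] on $(\bar I\times[0,2t_*])\setminus\{(x_*,t_*)\}$, each $u^\lambda$ is a $C^\infty$ solution of \eqref{eq:P} with $0<u^\lambda<u^+$;
\item[(iii)] $C^{-1}(t-t_*)^p\le\min u^\lambda(\cdot,t)\le C(t-t_*)^p$ for an even integer $p$ and a constant $C$.
\end{itemize}
\end{thm}

\begin{coro}\label{coro}
Let $m_1,m_2,\alpha,\chi>0$. Let $\Omega=I$ or $\Omega=I\times\Omega'$, with $\Omega'$ a bounded convex domain in $\R$ or $\R^2$. There is a smooth, strictly mixed initial state from which \eqref{eq:syst} has a continuum of weak solutions. They are pairwise distinct on an interval $[0,2t_*]$. On this interval they are smooth and strictly mixed for $t\ne t_*$, and they satisfy
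\[
\mathcal E(c(t))+\sum_{i=1,2}m_i\int_0^t\!\!\int_\Omega c_i|\nabla\mu_i|^2\,dx\,ds=\mathcal E(c(0)).
\]
\end{coro}

\begin{rem}\rm
Consider a dissipation inequality that is valid for positive classical solutions and whose functional is continuous in $H^1$. By (ii), it holds for every $u^\lambda$, also across $t_*$. This covers the entropy estimate of \cite{EG} and, for \eqref{eq:tfe}, those of \cite{BBD,BP}. None of these inequalities selects a branch.
\end{rem}

\begin{rem}\rm
The data are finely tuned, and we do not claim that branching is generic. The proof does not cover a logarithmic potential at the phase that vanishes, since $f$ must be smooth at $0$. It does not tell which continuation the minimizing movement scheme selects.
\end{rem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We correct $\bar Y$ to a family of exact solutions $\bar Y+Z$. The principal part of the equation for $Z$ is
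\[
\Ll Z=Z_t+\varrho^2Z'''',\qquad Z=Z''=0\ \text{ on }\p I .
\]
Section~\ref{ssec:spaces} introduces weighted spaces. We invert a damped version of $\Ll$ in Section~\ref{ssec:damped}, and the operator with a closed neck in Section~\ref{ssec:closed}. These two results are combined into a right inverse of $\Ll$ in Section~\ref{ssec:inverse}. The remaining terms of the equation are estimated in Section~\ref{ssec:nonlin}. The branches are constructed in Section~\ref{ssec:fixed}.

\subsection{Weighted spaces}\label{ssec:spaces}
We write $\|\cdot\|$ for the norm of $L^2(Q)$, and set
\[
\sigma=(d^{-2}+T^{-1})^{-1/2},\qquad I_t=[-\sqrt\tau,\sqrt\tau],\qquad \Theta=\omega(y/\sqrt\tau),\qquad \zeta=\omega_{r_1}.
\]
Then $C^{-1}\sqrt T\,d\le\sigma\le\min(d,\sqrt T)$. A $y$-derivative of $d$ or $\sigma$ costs a factor $C/d$, a $t$-derivative costs $C/d^2$, and $|\varrho'|\le C$. We call $\{y\in I_t\}$ the \emph{core}. In the core $d\simeq\sigma\simeq\sqrt\tau$, while $\varrho\simeq d$ for $|y|\ge\sqrt\tau/2$.

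For $k\in\R$, let $\bW^k$ be the space of functions that vanish on $\p I$ and satisfy
\[
\|\Phi\|_k^2:=\iint_Qd^{-2k}\Big(\Phi''^2+\frac{\Phi^2}{\sigma^2\varrho^2}\Big)<\infty .
\]
An integration by parts gives
\begin{equation}\label{eq:I1}
\|d^{-k}(\sigma d)^{-1/2}\Phi'\|+\|d^{-k}(\sigma d)^{-1}\Phi\|\le C\|\Phi\|_k .
\end{equation}
Put $\core{\Phi}^2=\int_{I_t}(\Phi''^2+\tau^{-1}\varrho^{-2}\Phi^2)\,dy$, so that $\int\tau^{-k}\core{\Phi}^2dt\le C\|\Phi\|_k^2$. The Sobolev inequality on $I_t$, followed by an average over $|y|<\ell$, gives
\begin{equation}\label{eq:I2}
\sup_{I_t}\big(|\Phi'|+\tau^{-1/2}|\Phi|\big)\le C\tau^{1/4}\core{\Phi},\qquad |\Phi(0,t)|\le C(\ell\tau)^{1/2}\core{\Phi}.
\end{equation}

Sources are paired with test functions by $\langle F,\psi\rangle=\iint F\psi/\varrho^2$. In particular $\langle\Ll\Phi,\psi\rangle=\iint(\Phi_t\psi/\varrho^2+\Phi''\psi'')$ for smooth $\psi$ vanishing on $\p I$ and near the origin. Such $\psi$ are dense in $\bW^{-k}$. We denote by $\|F\|_{k,*}$ the norm in the dual of $\bW^{-k}$.

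Higher derivatives concentrate in the neck, and we measure them with the weaker weight $w_k=d^{p/2-k}\sigma$. The spaces $\bF^k$ of sources and $\bE^k$ of solutions are defined by the norms
\begin{align*}
\|F\|_{\bF^k}&=\|F\|_{k,*}+\|w_kF/\varrho\|,\\
\|\Phi\|_{\bE^k}&=\|\Phi\|_k+\|w_k\Phi_t/\varrho\|+\|w_k\varrho\,\Phi''''\|
+\sup_t\big(\|d^{-k}\Phi/\varrho\|_{L^2(I)}+\|w_k\Phi''\|_{L^2(I)}\big),
\end{align*}
with $\Phi=\Phi''=0$ on $\p I$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:suff}
\|F\|_{\bF^k}\le C\|d^{-k}\sigma F/\varrho\| .
\end{equation}
For functions of time alone we use the norm $|B|_k^2=\int_{-T}^T\tau^{-k-3/2}B^2dt$. For $k\ge0$ and $B=\int_0^tb$, Hardy's inequality reads $|B|_k\le C|b|_{k-2}$.

A source that does not vanish in the neck drives a net flux through it. The following lemma separates this flux.

\begin{lem}\label{lem:neck}
Let $k\ge0$, and let $F$ be supported in the core with $|F|\le a(t)$. Set
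\[
b=\int F\varrho^{-2}dy\Big/\int\Theta\varrho^{-2}dy,\qquad B=\int_0^tb .
\]
Then $|b|\le Ca$ and $\|F-\Ll(B\Theta)\|_{\bF^k}\le C|a\log\tau|_{k-2}$. If $F$ is even in $y$, the factor $\log\tau$ can be dropped.
\end{lem}

\begin{proof}
The bound on $b$ follows from $\int\Theta\varrho^{-2}\simeq\int_{I_t}\varrho^{-2}\simeq1/\ell$. We have
\[
F-\Ll(B\Theta)=(F-b\Theta)-B\Ll\Theta .
\]
The last term is $O(|B|/\tau)$ and is supported where $\varrho\simeq\sqrt\tau$. By \eqref{eq:suff}, its norm is at most $C|B|_k$.

Next, $\|w_k(F-b\Theta)/\varrho\|^2\le C\int\tau^{1-k}a^2dt$. Finally, $(F-b\Theta)/\varrho^2$ has mean zero in $y$, so a test function $\psi$ can be replaced by $\psi-\psi(0,t)$. By \eqref{eq:I2}, the integral in $y$ is then at most $Ca|\log\tau|\tau^{1/4}\core{\psi}$. If $F$ is even, we may also subtract $y\psi'(0,t)$. What remains of $\psi$ is bounded by $|y|^{3/2}\core{\psi}$, and the logarithm disappears. Integration in time concludes the proof.
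\end{proof}

\subsection{Energy estimate for a damped problem}\label{ssec:damped}
The weight $d^{-k}$ is incompatible with the forward evolution only inside a backward parabola. We add a damping term there.

\begin{lem}\label{lem:damped}
Let $k\ge2$. There are constants $L,\Lambda$ such that, with $\Cc=\{t<0,\ y^2\le2L\tau\}$, the problem
\[
\Ll\Phi+\Lambda\tau^{-1}\mathbf 1_\Cc\Phi=F,\qquad \Phi(\cdot,-T)=0
\]
has a unique solution $\Phi=\mathcal DF\in\bW^k$ whenever $\|F\|_{k,*}<\infty$. It satisfies $\|\Phi\|_k\le C\|F\|_{k,*}$. If $F=0$ for $t<0$, then $\Phi=0$ for $t<0$.
\end{lem}

\begin{proof}
Choose $\vartheta_1$ smooth and positive on $\R^2\setminus\{0\}$, with $\vartheta_1(sy,s^2t)=s\vartheta_1(y,t)$ for $s>0$, and with $\vartheta_1^2=y^2+t$ on $\{t\ge-y^2/2\}$. For $L\ge1$ put
\[
\vartheta(y,t)=\vartheta_1(y,Lt),\qquad w=e^{-t/T}\vartheta^{-k},\qquad \psi=w\Phi,\qquad a=w'/w .
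\]
With constants independent of $L$, we have $\varrho\le C\vartheta$, $|\vartheta'|\le C$ and $a^2+|a'|\le C\vartheta^{-2}$. Moreover,
\[
\Phi''(w^2\Phi)''=\big(\psi''-2a\psi'+(a^2-a')\psi\big)\big(\psi''+2a\psi'+(a^2+a')\psi\big).
\]
For every $\delta>0$, integration by parts gives $\int\vartheta^{-2}\psi'^2\le\delta\int\psi''^2+C_\delta\int\vartheta^{-4}\psi^2$. Hence, with $C_0$ independent of $L$,
\[
\int_I\frac{\Ll\Phi\;w\psi}{\varrho^2}\ge\frac12\frac{d}{dt}\int_I\frac{\psi^2}{\varrho^2}+\frac14\int_I\psi''^2
+\int_I\Big(-\frac{w_t}w+\frac{pt^{p-1}}{2\varrho^2}-\frac{C_0}{\vartheta^2}\Big)\frac{\psi^2}{\varrho^2}.
\]
Outside $\Cc$ we have $-w_t/w=T^{-1}+kL/(2\vartheta^2)$, and $pt^{p-1}/\varrho^2\ge-C\vartheta^{-2}$ with $C$ independent of $L$. Fix $L$ so large that the bracket exceeds $T^{-1}+\vartheta^{-2}$ there. In $\Cc$ the bracket is at least $T^{-1}-C/\tau$. For $\Lambda$ large we thus obtain
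\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\int_I\frac{\psi^2}{\varrho^2}+\int_I\Big(\frac{\psi''^2}4+\Big(\frac1T+\frac1{\vartheta^2}\Big)\frac{\psi^2}{\varrho^2}\Big)
\le\int_I\big(\Ll\Phi+\Lambda\tau^{-1}\mathbf 1_\Cc\Phi\big)\frac{w\psi}{\varrho^2}.
\end{equation}
Now $\vartheta\simeq d$, so the time integral of the second term is equivalent to $\|\Phi\|_k^2$.

Inequality \eqref{eq:energy} holds for every $\Phi\in\bW^k$ with $\|\Ll\Phi\|_{k,*}<\infty$. Indeed, it holds for $(1-\omega(d/\delta))\Phi$, and by \eqref{eq:I1} the errors caused by this cutoff tend to zero with $\delta$. This gives the estimate, uniqueness and the last assertion.

For existence we use Lions' lemma \cite[Chapter III]{Lions}. It states that if a bilinear form on $H\times H_0$, with $H_0$ a subspace of a Hilbert space $H$, is continuous in its first argument and coercive on $H_0$, then it represents on $H_0$ every element of $H'$. Take $H=\bW^k$, and let $H_0$ consist of its smooth elements that vanish near the origin and near $t=T$. The weak form of the problem, tested with $w^2\varphi$ for $\varphi\in H_0$, is coercive by \eqref{eq:energy}.
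\end{proof}

\subsection{The problem with a closed neck}\label{ssec:closed}
We call $k\ge2$ \emph{admissible} if the distance from $k+\frac12$ to $\mathbb Z$ is at least $\frac14$. For $s>0$ set
\[
[V]_s^2=s^{-2k}\iint_{|y|<s,\ |t|<s^2}\Big(s^2\frac{V_t^2}{y^2}+V''^2+\frac{V^2}{s^2y^2}\Big).
\]

\begin{lem}\label{lem:closed}
Let $k$ be admissible. Let $g$ be supported in $\Cc\cap\{t>-T\}$, with $\|d^{1-k}g/y\|\le1$. There is a function $V$ on $\R^2$, depending linearly on $g$, such that for a.e.\ $t$
\begin{equation}\label{eq:closed}
\int_\R\Big(\frac{V_t\psi}{y^2}+V''\psi''\Big)dy=\int_\R\frac{g\psi}{y^2}\,dy
\end{equation}
for all compactly supported $\psi\in H^2(\R)$ with $\psi(0)=0$, and
\[
\sum_{j\in\mathbb Z}[V]_{2^j}^2\le C,\qquad [V]_{r_1}\le CT^{1/16}.
\]
\end{lem}

\begin{proof}
First let $g$ be any function supported in $\{-1\le t\le-\frac14\}$ with $\iint g^2/y^2\le1$. The closed form $\int V''^2$ defines a nonnegative self-adjoint operator in $L^2(\R,y^{-2}dy)$. Let $V^c$ be the solution of \eqref{eq:closed} given by its semigroup, with $V^c=0$ for $t\le-1$. Testing with $V^c$ and with $V_t^c$ gives $[V^c]_s\le Cs^{1-k}$ for $s\ge1$. By the spectral theorem, all time derivatives of $V^c$ are bounded in the form domain for $|t|\le\frac18$.

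Let $V_j=\p_t^jV^c(\cdot,0)/j!$. Each $V_j$ lies in $H^2_{\rm loc}$ and vanishes at $0$, so $V_j=V_j'(0)y+O(|y|^{3/2})$. For $y\ne0$ we have
\[
V_j''''=-(j+1)V_{j+1}/y^2 .
\]
Four integrations turn an expansion of $V_{j+1}$ into an expansion of $V_j$ that is two orders more accurate. By induction, every $V_j$ has expansions to all orders
\[
V_j\sim\sum_{i\ge1}y^i\big(a_{ij}^\pm+b_{ij}^\pm\log|y|\big)\qquad\text{as }y\to0^\pm,
\]
with $b_{1j}^\pm=b_{2j}^\pm=0$. They may be differentiated termwise, and their coefficients and remainders depend linearly and boundedly on $g$. For functions of this type, the weak formulation amounts to the equation on $\{y\neq0\}$ together with the continuity of the first two derivatives at $0$. Thus $a_{ij}^+=a_{ij}^-$ for $i=1,2$.

The operator $\p_t+y^2\p_y^4$ lowers the degree $i+2j$ by exactly two. Therefore the truncated series
\[
\Pi=\sum_{i+2j<k+1/2}t^jy^i\big(a_{ij}^\pm+b_{ij}^\pm\log|y|\big)\qquad(\pm y>0)
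\]
solves \eqref{eq:closed} on $\R^2$ with zero right-hand side. A term of degree $\nu$ contributes at most $Cs^{\nu-k-1/2}(1+|\log s|)$ to $[\,\cdot\,]_s$. Set $V=V^c-\Pi$. For $s\ge1$, admissibility gives $[V]_s\le Cs^{-1/8}$. For small $s$, expand $V^c$ in $t$ to a high order and then expand each $V_j$ in $y$. Only terms and remainders of degree at least $k+\frac34$ survive in $V$. Hence $[V]_s\le Cs^{1/8}$ for $s\le1$.

In the general case, let $s_i=2^{-i}\sqrt T$ for $i\ge0$, and let $g_i$ be the part of $g$ with $s_i^2/4<\tau\le s_i^2$. By scaling, the corresponding solution $V^{(i)}$ satisfies
\[
[V^{(i)}]_s\le C\min(s/s_i,\,s_i/s)^{1/8}\,\|d^{1-k}g_i/y\| .
\]
We sum over $i$ and use Young's inequality for sequences.
\end{proof}

\subsection{A right inverse}\label{ssec:inverse}

\begin{prop}\label{prop:inverse}
Let $k$ be admissible and $T$ small. There is a linear operator $\Rr_k:\bF^k\to\bE^k$, bounded uniformly in $T$, with $\Ll\Rr_kF=F$. If $F=0$ for $t<0$, then $\Rr_kF=0$ for $t<0$.
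\end{prop}

No condition is imposed at $t=-T$. The trace of $\Rr_kF$ at that time is chosen by the construction, and this is how the initial datum gets tuned.

\begin{proof}
\emph{Step 1: sources supported in $\Cc$.} Let $F$ be supported in $\Cc$ with $\|d^{1-k}F/\varrho\|\le1$. We construct $\mathcal PF$, linear in $F$, with
\begin{equation}\label{eq:param}
\|\mathcal PF\|_k\le C,\qquad \|\Ll\mathcal PF-F\|_{k,*}\le CT^{1/16}.
\end{equation}
For small $T$, both $\Cc\cap Q$ and the core lie in $\{\zeta=1\}$. Let $V$ be given by Lemma~\ref{lem:closed} for $g=y^2F/\varrho^2$. Then $\|\zeta V\|_k\le C$. Here, on the shells $d\simeq s\ge\sqrt T$, where $\sigma^2\simeq T$, we use
\[
\sup_{|t|<s^2}\int_{|y|<s}V^2/y^2\le Cs^{2k}[V]_s^2 .
\]
The function
\[
a(t)=\|V_t/y\|_{L^2(I_t)}+\|F/\varrho\|_{L^2(I_t)}+\tau^{-1/2}\|V''\|_{L^2(I_t)}
\]
satisfies $\int\tau^{1-k}a^2dt\le C$.

Let $\|\psi\|_{-k}\le1$ and $\psi_1=\psi-\psi(0,t)\Theta$. Testing \eqref{eq:closed} with $\zeta\psi_1$ gives
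\[
\langle\Ll(\zeta V)-F,\psi_1\rangle=-\iint\frac{t^p\,\zeta V_t\,\psi_1}{y^2\varrho^2}+\iint\big((\zeta V)''\psi''-V''(\zeta\psi)''\big).
\]
The last integrand vanishes where $\zeta$ is locally constant, so this integral is at most $C[V]_{r_1}$. In the core, $|\psi_1/y|\le C\tau^{1/4}\core{\psi}$ by \eqref{eq:I2}, and $\|t^p/\varrho^2\|_{L^2(I_t)}\le C\ell^{1/2}$. The core therefore contributes at most
\[
C\int a\,\tau^{1/4}\ell^{1/2}\core{\psi}\,dt\le C\sup_t(\ell/\sqrt\tau)^{1/2}\le CT
\]
to the first integral. Outside the core $t^p/\varrho^2\le T^{p-1}$, so the rest of that integral is at most $CT$ as well.

It remains to treat $\langle\Ll(\zeta V)-F,\psi(0,t)\Theta\rangle=\int\psi(0,t)e(t)\,dt$, where
\[
e=\int\big((V_t-F)\Theta\varrho^{-2}+V''\Theta''\big)dy,\qquad |e|\le C\ell^{-1/2}a .
\]
Let $b=e/\int\Theta\varrho^{-2}dy$ and $B=\int_0^tb$. Then $|b|\le C\ell^{1/2}a$, so $|b|_{k-2}\le CT$. By Hardy's inequality,
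\[
\|B\Theta\|_k^2\le C\int\tau^{-k-1}\ell^{-1}B^2dt\le C\int\tau^{1-k}\ell^{-1}b^2dt\le C .
\]
As in the even case of Lemma~\ref{lem:neck}, $\langle\Ll(B\Theta),\psi\rangle$ differs from $\int\psi(0,t)e\,dt$ by at most $C|b|_{k-2}$. Hence $\mathcal PF=\zeta V-B\Theta$ satisfies \eqref{eq:param}.

\emph{Step 2: a weak right inverse.} For $\|F\|_{k,*}<\infty$ put
\[
\mathcal QF=\mathcal DF+\mathcal P(\Lambda\tau^{-1}\mathbf 1_\Cc\,\mathcal DF).
\]
In $\Cc$ we have $\tau\simeq d^2\simeq\sigma^2$. Lemma~\ref{lem:damped} and \eqref{eq:param} thus give
\[
\|\mathcal QF\|_k\le C\|F\|_{k,*},\qquad \|F-\Ll\mathcal QF\|_{k,*}\le CT^{1/16}\|F\|_{k,*}.
\]
So $\mathcal Q\sum_{j\ge0}(1-\Ll\mathcal Q)^j$ is a bounded right inverse of $\Ll$ with values in $\bW^k$. If $F=0$ for $t<0$, then $\mathbf 1_\Cc\mathcal DF=0$ and $\Ll\mathcal QF=F$. In that case the right inverse returns $\mathcal DF$, which vanishes for $t<0$.

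\emph{Step 3: regularity.} Extend $F\in\bF^k$ by zero to $I\times(-2T,2T)$, apply Step 2 on that cylinder, and call the result $\Phi$. We define $\Rr_kF$ as the restriction of $\Phi$ to $Q$. Integrating \eqref{eq:energy} from a time in $(-2T,-T)$, and averaging over that time, we get
\[
\sup_{|t|<T}\|d^{-k}\Phi/\varrho\|_{L^2(I)}\le C\|F\|_{k,*}.
\]
Away from the origin $\Ll$ is uniformly parabolic with smooth coefficients. So $\Phi_t$ and $\Phi''''$ are locally square integrable there, up to $\p I$, and $\Phi''=0$ on $\p I$.

Let $\phi=\omega(t/2T)(1-\omega(d/\delta))$ and $\Psi=\phi^4w_k\Phi$. The weight $\phi^4w_k$ is independent of $y$ near $\p I$. Hence $\Psi=\Psi''=0$ on $\p I$, and for every $t_1$
\[
\iint_{t<t_1}\Big(\frac{\Ll\Psi}\varrho\Big)^2=\iint_{t<t_1}\Big(\frac{\Psi_t^2}{\varrho^2}+\varrho^2\Psi''''^{\,2}\Big)+\int_I\Psi''(y,t_1)^2dy .
\]
Expand $\Psi_t/\varrho$ and $\varrho\Psi''''$, with norms now taken on the larger cylinder. By \eqref{eq:I1}, the terms in which the weight is differentiated are bounded in $L^2$ by $C\|\Phi\|_k+C\|a_1\Phi'''\|$, where $a_1=\phi^3w_k\varrho/d$. Since $|a_1'|\le Cd^{-k}$, an integration by parts gives
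\[
\|a_1\Phi'''\|^2\le C\|\Phi\|_k\big(\|\phi^4w_k\varrho\,\Phi''''\|+\|\Phi\|_k\big).
\]
This term can therefore be absorbed. Letting $\delta\to0$, we bound $\|w_k\Phi_t/\varrho\|$, $\|w_k\varrho\Phi''''\|$ and $\sup_t\|(w_k\Phi)''\|_{L^2(I)}$ on $Q$ by $C\|F\|_{\bF^k}$. Interpolating the last quantity with $\sup_t\|d^{-k}\Phi/\varrho\|_{L^2(I)}$ gives the bound on $\sup_t\|w_k\Phi''\|_{L^2(I)}$.
\end{proof}

\subsection{Estimate of the remaining terms}\label{ssec:nonlin}
We use the two admissible exponents
\[
n=3p-\frac p{16},\qquad \hat n=n+\frac54 .
\]
Consider corrections $Z=B\Theta+\Phi$ with $B(0)=0$. Let $\|Z\|_{\mathbb X}$ be the infimum of $|\dot B|_{n-2}+\|\Phi\|_{\bE^n}$ over such decompositions. We need three bounds:
\begin{gather}
\sum_{j\le2}\|d^{j-2-n}\p_y^jZ\|+\|w_n\varrho Z''''\|\le C\|Z\|_{\mathbb X},\label{eq:Z1}\\
|Z|+|Z'|\le CT^{-1/2}\|Z\|_{\mathbb X}\;d^{p/2+2}\varrho^2,\label{eq:Z2}\\
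\int_{-T}^T\tau^{p/4-n+1/2}\|Z\|_{C^2(I_t)}^2\,dt\le C\|Z\|_{\mathbb X}^2.\label{eq:Z3}
\end{gather}
For $B\Theta$ they follow from Hardy's inequality and from $|B(t)|\le C\tau^{n/2+1/4}|\dot B|_{n-2}$. Now let $\|\Phi\|_{\bE^n}\le1$. Then \eqref{eq:Z1} follows from \eqref{eq:I1}. For \eqref{eq:Z2}, take an interval of length comparable to $d$ containing the given point. On it,
\[
\|\Phi\|_{L^2}\le Cd^{n+1},\qquad \|\Phi''\|_{L^2}\le CT^{-1/2}d^{n-p/2-1}.
\]
The Gagliardo-Nirenberg inequality, with exponents $\frac14$ and $\frac34$, gives $|\Phi|+|\Phi'|\le CT^{-1/2}d^{n-3p/8-1}$. Since $n-\frac{3p}8=2p+\frac p2+\frac p{16}$ and $d^{2p}\le C\varrho^2$, this implies \eqref{eq:Z2} for large $p$. Finally, \eqref{eq:Z3} follows from \eqref{eq:Z1} and from the Sobolev and Hardy inequalities on $I_t$:
\[
\|\Phi''\|_{L^\infty}^2\le C\|\Phi''\|_{L^2}\big(\|\Phi'''\|_{L^2}+\tau^{-1/2}\|\Phi''\|_{L^2}\big),\qquad
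\|\Phi'''\|_{L^2}\le C\big(\|y\Phi''''\|_{L^2}+\tau^{-1/2}\|\Phi''\|_{L^2}\big).
\]

The correction $Z$ changes the height of the neck by
\[
\gamma(Z)=Z'(0,t)+3Z(0,t).
\]
A change $\xi(t)$ of this height acts on the solution through the source $F_\xi=\xi\,q\,\Theta/\varrho^2$. Indeed, with $v=\sM[\bar Y+Z]-\sM[\bar Y]$, relations \eqref{eq:Mbar} and \eqref{eq:Wbar} give
\begin{equation}\label{eq:split}
\Nn[\bar Y+Z]=\Nn[\bar Y]+\Ll Z-F_{\gamma(Z)}+\Mm(Z),
\end{equation}
where
\[
\Mm(Z)=(\beta_1+\beta_2)\varrho^2Z''''+vZ''''+\sM[\bar Y+Z]\big(\sG[\bar Y+Z]-\sG[\bar Y]\big)
+\Big(vW_1-\frac{q\,(v-\gamma(Z)\Theta)}{\varrho^2}\Big).
\]
The next lemma shows that $\Mm$ is small, even when measured with the larger exponent $\hat n$.

\begin{lem}\label{lem:M}
Let $p$ be large, and let $T$ be small depending on $r$. If $\|Z_1\|_{\mathbb X},\|Z_2\|_{\mathbb X}\le CT^{3/4}$, then
\[
\|\Mm(Z_1)-\Mm(Z_2)\|_{\bF^{\hat n}}\le\big(Cr^{3/4}+C_rT^{1/4}\big)\|Z_1-Z_2\|_{\mathbb X}.
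\]
\end{lem}

\begin{proof}
Write $Z=Z_1-Z_2$ and $v=v_1-v_2$. By \eqref{eq:Z2} we have $|v_i|\le CT^{1/4}\varrho^2$, so $\sM[\bar Y+Z_i]\simeq\varrho^2$. By the mean value theorem $v=a\,\su[Z]$, with $|a|\le C$, and with $|a-1|\le C\varrho$ in the core. We treat the four terms of $\Mm$ in turn.

\emph{First term.} By \eqref{eq:Mbar}, \eqref{eq:suff} and \eqref{eq:Z1}, the part with $\beta_2$ has norm at most $Cr\|Z\|_{\mathbb X}$. Likewise $\|w_{\hat n}\beta_1\varrho Z''''\|\le Cr^{3/4}\|Z\|_{\mathbb X}$. For the dual norm we integrate by parts and use \eqref{eq:I1}:
\[
|\langle\beta_1\varrho^2Z'''',\psi\rangle|=\Big|\iint Z''(\beta_1\psi)''\Big|\le Cr^{3/4}\|d^{-n}Z''\|\,\|\psi\|_{-\hat n}.
\]
All the other terms are estimated through \eqref{eq:suff}.

\emph{Second term.} The difference is $vZ_1''''+v_2Z''''$. By \eqref{eq:Z1} and \eqref{eq:Z2}, its norm is at most $CT^{-1/2}T^{3/4}\|Z\|_{\mathbb X}$.

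\emph{Third term.} Since $\sG$ is smooth and affine in $Y''$, \eqref{eq:Z2} bounds the difference pointwise by
\[
C\varrho^2\sum_{j\le2}\Big(|\p_y^jZ|+T^{-1/2}\|Z\|_{\mathbb X}\big(|\p_y^jZ_1|+|\p_y^jZ_2|\big)\Big).
\]
As $\sigma\varrho\,d^{-5/4}\le CT^{3/8}$, \eqref{eq:Z1} bounds its norm by $CT^{3/8}\|Z\|_{\mathbb X}$.

\emph{Fourth term.} Outside the core, $|W_1|+|q|/\varrho^2\le C_r\varrho$. In the core, \eqref{eq:jet} gives $|v-\gamma(Z)\Theta|\le C\tau^{-1/2}\varrho\|Z\|_{C^2(I_t)}$. So the difference is bounded by
\[
C_r\,\varrho\,(|Z|+|Z'|)+C_r\,\tau^{p-\kappa}\varrho^{-1}\|Z\|_{C^2(I_t)}\mathbf 1_{I_t}.
\]
The first part has norm at most $C_rT^{3/8}\|Z\|_{\mathbb X}$, by \eqref{eq:Z1}. Since $\int_{I_t}\varrho^{-4}\le C\ell^{-3}$, the squared norm of the second part is at most
\[
C_r\int\tau^{p/2-n-\kappa}\|Z\|_{C^2(I_t)}^2dt .
\]
By \eqref{eq:Z3}, this is at most $C_rT\|Z\|_{\mathbb X}^2$ for large $p$.
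\end{proof}

\subsection{Construction of the branches}\label{ssec:fixed}
We first remove the residual. Apply Lemma~\ref{lem:neck} to $-\Theta\Nn[\bar Y]$, call the resulting function $B_0$, and set
\[
F^0=-\Nn[\bar Y]-\Ll(B_0\Theta).
\]
We fix $p$ so large that $p/16$ exceeds all the losses $\kappa$. We then use \eqref{eq:Rbar}, together with \eqref{eq:suff} for the part $(1-\Theta)\Nn[\bar Y]$, and obtain
\begin{equation}\label{eq:res}
|\dot B_0|_{n-2}+\|F^0\|_{\bF^{\hat n}}\le C_rT .
\end{equation}

The next lemma is the rigorous form of the linearized neck equation of Section~\ref{ssec:formal}. Let $\Hh\xi(t)=2p\int_0^t\xi(s)\,ds/s$.

\begin{lem}\label{lem:feedback}
There are linear maps $\mathcal S$ and $\mathcal J$ with $\Ll\mathcal S\xi=F_\xi+\mathcal J\xi$ and
\[
\|\mathcal S\xi\|_{\mathbb X}\le C|\xi|_n,\qquad
\|\mathcal J\xi\|_{\bF^{\hat n}}+|\gamma(\mathcal S\xi)-\Hh\xi|_n\le CT^{1/4}|\xi|_n .
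\]
If $\xi=0$ for $t<0$, the same holds for $\mathcal S\xi$ and $\mathcal J\xi$.
\end{lem}

\begin{proof}
The source $F_\xi$ is even, and $|F_\xi|\le C|\xi|/\tau$. Let $b$ and $B$ be given by Lemma~\ref{lem:neck}. Since $\int_\R(y^2+\ell^2)^{-1}dy=\pi/\ell$ and $\int_\R(y^2+\ell^2)^{-2}dy=\pi/(2\ell^3)$, we have
\[
3b=\frac{3q\,\xi}{2\ell^2}\big(1+O(\tau)\big)=\frac{2p\,\xi}t\big(1+O(\tau)\big).
\]
Hence $|3B-\Hh\xi|_n\le CT|\xi|_n$.

Let $\Phi=\Rr_n(F_\xi-\Ll(B\Theta))$, so that $\|\Phi\|_{\bE^n}\le C|\xi|_n$. Let $\Phi^e$ be the even part of $\Phi$ on $[-r_1,r_1]$. On this interval $\varrho$ is even, so $\Phi^e$ solves the same equation as $\Phi$. Set
\[
\mathcal S\xi=B\Theta+\zeta\Phi^e,\qquad \mathcal J\xi=\varrho^2\big((\zeta\Phi^e)''''-\zeta(\Phi^e)''''\big).
\]
On $\{r_1/2\le|y|\le r_1\}$ the norms of $\Phi$ in $L^2_tH^2_y$ and $L^2_tH^4_y$ are at most $C|\xi|_n$ and $CT^{-1/2}|\xi|_n$. Its norm in $L^2_tH^3_y$ is thus at most $CT^{-1/4}|\xi|_n$. Together with $\sigma\le\sqrt T$ and \eqref{eq:suff}, this gives the bounds on $\mathcal S\xi$ and $\mathcal J\xi$.

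Finally, $\mathcal S\xi$ is even, so $\gamma(\mathcal S\xi)=3B+3\Phi(0,t)$. By \eqref{eq:I2}, $|\Phi(0,\cdot)|_n\le CT|\xi|_n$.
\end{proof}

The operator $1-\Hh$ annihilates $t_+^{2p}$. It has the right inverse
\[
\mathcal Ig(t)=g(t)-2p\,t^{2p}\int_t^{\pm T}s^{-2p-1}g(s)\,ds\qquad(\pm t>0).
\]
Since $n+\frac12<4p$, Hardy's inequality gives $|\mathcal Ig|_n\le C|g|_n$. We also have $|t_+^{2p}|_n\le T$.

\begin{prop}\label{prop:fixed}
If $r$ is small and then $T$ is small, there are pairwise distinct $Z^\lambda$, $\lambda\in[0,1]$, which coincide for $t<0$ and satisfy
\[
\Nn[\bar Y+Z^\lambda]=0,\qquad \|Z^\lambda\|_{\mathbb X}\le CT^{3/4}.
\]
\end{prop}

\begin{proof}
To a pair $(\xi,\Phi)$ in the ball $|\xi|_n+\|\Phi\|_{\bE^{\hat n}}\le T^{3/4}$ we associate
\[
Z=B_0\Theta+\mathcal S\xi+\Phi
\]
and
\[
\mathcal T_\lambda(\xi,\Phi)=\Big(\lambda t_+^{2p}+\mathcal I\big(\gamma(Z)-\Hh\xi\big),\ \ \Rr_{\hat n}\big(F^0-\mathcal J\xi-\Mm(Z)\big)\Big).
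\]
By \eqref{eq:I2} we have $|\gamma(\Phi)|_n\le CT^{1/8}\|\Phi\|_{\hat n}$. This is where $\hat n>n+1$ is needed. By Lemmas~\ref{lem:M} and~\ref{lem:feedback}, the Lipschitz constant of $\mathcal T_\lambda$ on the ball is therefore at most $Cr^{3/4}+C_rT^{1/8}$. By \eqref{eq:res} and $\Mm(0)=0$, the norm of $\mathcal T_\lambda(0,0)$ is at most $C_rT$. Choosing first $r$ and then $T$, we make $\mathcal T_\lambda$ a contraction of the ball. Let $(\xi^\lambda,\Phi^\lambda)$ be its fixed point, and let $Z^\lambda$ be the associated function.

Applying $1-\Hh$ to the first component gives $\xi^\lambda=\gamma(Z^\lambda)$. Applying $\Ll$ to the second component gives
\[
\Ll Z^\lambda=-\Nn[\bar Y]+F_{\xi^\lambda}-\Mm(Z^\lambda).
\]
So $\Nn[\bar Y+Z^\lambda]=0$ by \eqref{eq:split}.

The first component of the fixed point equation also reads
\[
\lambda t_+^{2p}=\big(1-\mathcal I(1-\Hh)\big)\gamma(Z^\lambda).
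\]
Thus $Z^\lambda$ determ ines $\lambda$, and the $Z^\lambda$ are pairwise distinct.

By Proposition~\ref{prop:inverse} and Lemma~\ref{lem:feedback}, the restriction of $\mathcal T_\lambda(\xi,\Phi)$ to $t<0$ depends only on the restriction of $(\xi,\Phi)$ to $t<0$, and not on $\lambda$. The iterates starting from $(0,0)$ are therefore independent of $\lambda$ for $t<0$, and so are their limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a small perturbation in $H^1$, the function $u^\sharp$ vanishes at an interior point $x_*$, which we take as the origin. Reference profiles are dense among the functions of $H^1$ that have values in $[0,u^+]$ and vanish at $0$. Indeed, the prescribed germ is $O(x^2)$ and may be imposed on an arbitrarily small interval. Fix a reference profile $u_*$ close to $u^\sharp$, and define
\[
u^\lambda(X(y,t),t)=\su[\bar Y+Z^\lambda](y,t).
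\]
By \eqref{eq:Mbar} and \eqref{eq:Z2},
\[
\tfrac12\varrho^2\le\sM[\bar Y+Z^\lambda]\le2\varrho^2 .
\]
The function $u^\lambda$ is also uniformly close to $u_*$. So $0<u^\lambda<u^+$ except at the origin, and $\min u^\lambda(\cdot,t)\simeq t^p$.

Away from the origin, $Y=\bar Y+Z^\lambda$ belongs locally to $H^1_tL^2_y\cap L^2_tH^4_y$, and $Y'$ is H\"older continuous. Equation \eqref{eq:N} is uniformly parabolic there. The usual $L^q$ and Schauder bootstrap shows that $u^\lambda$ is smooth for $t>-T$ away from the origin. This holds up to $\p I$, by even reflection of $u^\lambda$.

The norm of $Z^\lambda$ controls $\sup_t\|w_n(Z^\lambda)''\|_{L^2(I)}$, and $w_n$ blows up at the origin. Hence $u^\lambda$ is continuous in time with values in $H^1$, also at $t=0$. The same bound gives $\sup_t\|Z^\lambda\|_{H^2}\le CT^{1/4}$. So $u^\lambda(\cdot,t)$ is as close to $u_*$ in $H^1$ as we wish when $r$ and $T$ are small. By Hardy's inequality $(Z^\lambda)'''\in L^2(Q)$, so $u^\lambda\in L^2_tH^2_x$.

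Positive classical solutions of \eqref{eq:P} are unique forward in time. Two branches that agree on $(0,T/2]$ would thus agree on $(0,T)$, which Proposition~\ref{prop:fixed} excludes. We conclude by restricting to $[-T/2,T/2]$ and shifting time, with $u^0=u^\lambda(\cdot,-T/2)$ and $t_*=T/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
Apply Theorem~\ref{thm:main} to \eqref{eq:local}. Let $c_1=u^\lambda$ and $c_2=1-c_1$, viewed as functions of the first coordinate, and let $\mu$ be as in \eqref{eq:local}. For $t\ne t_*$ define $\mu_1$ and $\mu_2$ by
\[
\p_x\mu_1=\frac{m_2c_2}{m_1c_1+m_2c_2}\,\mu_x,\qquad \mu_2=\mu_1-\mu,\qquad \int_I(c_1\mu_1+c_2\mu_2)=0 .
\]
Then $m_1c_1\p_x\mu_1=-m_2c_2\p_x\mu_2=\eta_0(c_1)\mu_x$. So \eqref{eq:syst} holds classically for $t\ne t_*$, and $\sum_im_ic_i|\p_x\mu_i|^2=\eta_0(c_1)\mu_x^2$. The energy identity holds on both sides of $t_*$, and it extends across $t_*$ by continuity in $H^1$. Consequently $c_i\p_x\mu_i$ is square integrable, and the weak formulation extends across $t_*$ too.

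The function $\bar\mu=c_1\mu_1+c_2\mu_2$ has mean zero, and
\[
\p_x\bar\mu=\sum_ic_i\p_x\mu_i+\mu\,\p_xc_1\in L^2_tL^1_x .
\]
Hence $\mu_1=\bar\mu+c_2\mu$ and $\mu_2=\bar\mu-c_1\mu$ are square integrable. It remains to continue each branch beyond $2t_*$ by \cite[Theorem 2.4]{CMN}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABB} R. Almgren, A. Bertozzi, M. P. Brenner, \emph{Stable and unstable singularities in the unforced Hele-Shaw cell}, Phys. Fluids 8 (1996).
\bibitem{BBD} E. Beretta, M. Bertsch, R. Dal Passo, \emph{Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation}, Arch. Ration. Mech. Anal. 129 (1995).
\bibitem{BF} F. Bernis, A. Friedman, \emph{Higher order nonlinear degenerate parabolic equations}, J. Differential Equations 83 (1990).
\bibitem{Bers} L. Bers, \emph{Local behavior of solutions of general linear elliptic equations}, Comm. Pure Appl. Math. 8 (1955).
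\bibitem{BP} A. L. Bertozzi, M. Pugh, \emph{The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{CMN} C. Canc\`es, D. Matthes, F. Nabet, \emph{A two-phase two-fluxes degenerate Cahn-Hilliard model as constrained Wasserstein gradient flow}, Arch. Ration. Mech. Anal. 233 (2019); arXiv:1712.06446.
\bibitem{CDG} P. Constantin, T. F. Dupont, R. E. Goldstein, L. P. Kadanoff, M. J. Shelley, S.-M. Zhou, \emph{Droplet breakup in a model of the Hele-Shaw cell}, Phys. Rev. E 47 (1993).
\bibitem{CENV} P. Constantin, T. Elgindi, H. Nguyen, V. Vicol, \emph{On singularity formation in a Hele-Shaw model}, arXiv:1708.08490.
\bibitem{CGR} M. Conti, A. Giorgini, G. Ricchi, \emph{Global weak solutions to the Cahn-Hilliard equation with degenerate mobility and singular diffusion}, arXiv:2608.06371.
\bibitem{CKV} C. M. Cuesta, H. Kn\"upfer, J. J. L. Vel\'azquez, \emph{Self-similar lifting and persistent touch-down points in the thin-film equation}, arXiv:1708.00243.
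\bibitem{EP} W. E, P. Palffy-Muhoray, \emph{Phase separation in incompressible systems}, Phys. Rev. E 55 (1997).
\bibitem{EG} C. M. Elliott, H. Garcke, \emph{On the Cahn-Hilliard equation with degenerate mobility}, SIAM J. Math. Anal. 27 (1996).
\bibitem{Rup} \emph{Finite-time rupture for the thin-film equation for $0<n<1$}, arXiv:2612.11577.
\bibitem{GKO} L. Giacomelli, H. Kn\"upfer, F. Otto, \emph{Smooth zero-contact-angle solutions to a thin-film equation around the steady state}, J. Differential Equations 245 (2008).
\bibitem{HHL} G. Heinze, K. Hopf, M. Liero, \emph{Dissipative solutions for fibred Wasserstein gradient flows of Cahn-Hilliard-type energies}, arXiv:2610.23718.
\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).
\bibitem{John} D. John, \emph{On uniqueness of weak solutions for the thin-film equation}, arXiv:1310.6222.
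\bibitem{Lions} J.-L. Lions, \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}, Springer, 1961.
\bibitem{MMT} M. Majdoub, N. Masmoudi, S. Tayachi, \emph{Uniqueness for the thin-film equation with a Dirac mass as initial data}, Proc. Amer. Math. Soc. 146 (2018).
\bibitem{OE} F. Otto, W. E, \emph{Thermodynamically driven incompressible fluid mixtures}, J. Chem. Phys. 107 (1997).
\bibitem{TC} R. Taranets, M. Chugunova, \emph{Contact-point behaviour and uniqueness of weak solutions to the thin-film equation}, arXiv:2612.00506.
\end{thebibliography}

\end{document}
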